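\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=25mm,right=25mm,top=25mm,bottom=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pg}{p_{\mathrm{guess}}}
\newcommand{\avg}[1]{\big\langle #1\big\rangle}

\title{Quantum-secure relativistic commitments\\ with CHSH mod $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The CHSH mod $d$ Bell inequality underlies the multi-round relativistic commitment protocol of Lunghi et al., whose security has been proved only against classical adversaries. We prove that the protocol is secure against arbitrary quantum adversaries. After $m$ rounds over a field with $d$ elements, the binding error is at most $7m\sqrt{\log_2(16d)/d}$, which matches the classical bound up to the logarithmic factor. The proof rests on a decoding theorem for CHSH mod $d$ that holds in every Hilbert space dimension: up to an additive error, Alice's $d$ measurements can be replaced by a single measurement that guesses Bob's input. More generally, we show that universal hashing to a large range increases a quantum guessing probability only by a small additive term.
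\end{abstract}

\section{Introduction}

The quantum bound of a Bell inequality has two main uses. Devices that come close to the bound can sometimes be identified from their statistics, which is called self-testing. The bound also limits what separated dishonest parties can achieve in a cryptographic protocol, whatever entanglement they share.

Both uses appear for the CHSH mod $d$ game of Buhrman and Massar \cite{BM}. Alice and Bob receive elements $x$ and $y$ of the field $\F_d$, and they win if their answers satisfy $a+b=xy$. The case $d=2$ is the game of Clauser, Horne, Shimony and Holt \cite{CHSH}. For uniform inputs the quantum value is at most
\begin{equation}\label{eq:BS}
\frac1d+\frac{d-1}{d\sqrt d},
\end{equation}
as shown in \cite{BM} for $d=3$ and by Bavarian and Shor \cite{BS} for all prime powers. Klep, Leijenhorst and Magron \cite{KLM} recently found the exact value for $d=3$, proved a robust self-testing statement, and asked what can be done for larger $d$.

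For large $d$, the main application of the game is bit commitment. A commitment lets a prover fix a value now and reveal it later. The verifier should learn nothing in between, and the prover should be unable to change the value. Quantum mechanics alone cannot guarantee both properties \cite{Mayers,LC}. They can be obtained by splitting the prover into agents who cannot communicate \cite{BGKW}, and Kent \cite{Kent99,Kent05} proposed to enforce this by distance and timing. A one-round protocol based on CHSH mod $d$ is secure against quantum provers \cite{CSST,Lunghi}, but the commitment expires once light has crossed from one agent to the other.

Lunghi et al.~\cite{Lunghi} extended this protocol to $m$ rounds, in which each round commits to the secret needed to open the previous one. Chakraborty, Chailloux and Leverrier \cite{CCL} and Fehr and Fillinger \cite{FF} proved that classical provers can cheat with advantage at most $O(m/\sqrt d)$. The protocol has since been used to keep a commitment for 24 hours \cite{Verbanis}. These works left security against quantum provers open, and to our knowledge it has remained open.

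In this paper, we solve that problem. Each round of the protocol is an instance of CHSH mod $d$, but of a kind that \eqref{eq:BS} does not cover. Bob's input is produced by the earlier rounds, so it has some unknown distribution $\pi$, and Alice has partial information about it. For classical players one conditions on this information and applies the bound $\max_y\pi(y)+\sqrt{2/d}$ from \cite{CCL}; see also \cite{PPP}. Quantum bounds of a similar form are known when Alice has no information and $\pi$ is uniform on a subset \cite{SCK,CL}. However, one cannot condition on quantum information. The standard substitutes, rewinding \cite{Unruh} and leftover hashing \cite{Renner,TSSR}, bound the winning probability by a \emph{root} of the probability that Alice can guess $y$. Iterating such a bound from the initial value $1/2$ does not give a small binding error, however large $d$ is.

Our first contribution is an inequality without this loss. A universal hash of a random variable is at most additively easier to guess from a quantum system than the variable itself, and the error does not depend on the dimension of the system (Theorem~\ref{thm:hash}). By duality, this becomes an operator inequality for arbitrary measurements. For CHSH mod $d$ it reads as follows, with
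\[
\eta_d=\min\Big\{3d^{-1/3},\ 7\sqrt{\log_2(16d)/d}\Big\}.
\]

\begin{thmA}[Theorem~\ref{thm:decode} and Theorem~\ref{thm:chsh}]\label{thm:a}
Let $d$ be a prime power, and let $\{A^x_a\}_{a\in\F_d}$, $x\in\F_d$, be measurements on a Hilbert space. There is a single measurement $\{E_{y,c}\}_{y,c\in\F_d}$ such that
\[
\frac1d\sum_{x\in\F_d}A^x_{xy+c}\preceq E_{y,c}+\eta_d I\qquad\text{for all }y,c\in\F_d.
\]
Consequently, however Bob's input is distributed and correlated with Alice's quantum system, the optimal winning probability in CHSH mod $d$ is within $\eta_d$ of the optimal probability that Alice guesses that input.
\end{thmA}

Our second contribution is the security proof. Because the error in Theorem~\ref{thm:a} is additive, the theorem can be applied once per round.

\begin{thmA}[Theorem~\ref{thm:binding}]\label{thm:b}
The $m$-round protocol over $\F_d$ is binding against quantum provers. The provers' behavior in the first round determines a measurement $\{E_s\}_{s\in\F_d}$ such that, whatever they do later, they open the value $s$ with probability at most $\Tr(E_s\varrho)+m\eta_d$. Here $\varrho$ is the state of the committing agent. In particular, the probabilities of opening $0$ and $1$ satisfy
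\[
p_0+p_1\le 1+2m\eta_d .
\]
\end{thmA}

The provers may share unlimited entanglement and exchange quantum messages at the speed of light. Up to the logarithm, the bound cannot be improved in general: when $d$ is a square, there are classical attacks with advantage of order $m/\sqrt d$ for $m$ up to order $\sqrt d$ \cite{BC}.

The Results section introduces the protocol, states the hashing inequality, and derives Theorems~\ref{thm:a} and~\ref{thm:b} from it. The Methods section proves the hashing inequality with the cube-root error, which already suffices for security. Appendix~\ref{app:sharp} proves the sharper error bound, and Appendix~\ref{app:model} justifies our model of the provers.

\section{Results}

\subsection{Preliminaries}

\subsubsection{Guessing and hashing}

We write $A\preceq B$ if $B-A$ is positive semidefinite, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. A \emph{measurement} is a finite family of positive semidefinite operators with sum $I$. It need not be projective.

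Let $\mathcal L$ be a finite set. An \emph{ensemble} $\omega=(\omega_\ell)_{\ell\in\mathcal L}$ is a family of positive semidefinite operators with $\sum_\ell\Tr\omega_\ell=1$. It describes a random label $\ell$ together with a quantum system that carries information about the label. Its guessing probability is
\[
\pg(\omega)=\max_{\{E_\ell\}}\sum_\ell\Tr(E_\ell\omega_\ell),
\]
where the maximum is over measurements. In finite dimension, semidefinite programming duality gives \cite{KRS}
\begin{equation}\label{eq:dual}
\pg(\omega)=\min\{\Tr\sigma:\ \sigma\succeq\omega_\ell\text{ for all }\ell\}.
\end{equation}

Let $x$ be a random variable with finitely many values, and let $h_x$ be maps from $\mathcal L$ to a finite set. For $0<\delta\le1$, the family $(h_x)$ is \emph{$\delta$-universal} if
\[
\Pr\nolimits_x[h_x(\ell)=h_x(\ell')]\le\delta\qquad\text{whenever }\ell\ne\ell'.
\]
We set
\[
\eta(\delta)=\min\Big\{3\delta^{1/3},\ 7\sqrt{\delta\log_2(16/\delta)}\Big\},
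\]
so that $\eta_d=\eta(1/d)$.

\subsubsection{CHSH mod $d$}\label{sec:chsh}

Fix a prime power $d$. For uniform $x\in\F_d$, the maps
\begin{equation}\label{eq:lines}
h_x(y,c)=xy+c,\qquad (y,c)\in\F_d^2,
\end{equation}
are $1/d$-universal, since two distinct lines meet at most once.

We use the following version of the game. Bob's input $y$ has a distribution $\pi$. The players share a state $\varrho^y$ on $\mathcal H_A\otimes\mathcal H_B$, which is allowed to depend on $y$. Alice's input $x$ is uniform and independent of $y$. The quantum value is
\[
\beta_q(\pi,\varrho)=\sup\ \frac1d\sum_{x,y}\pi(y)\sum_{a+b=xy}\Tr\big((A^x_a\otimes B^y_b)\varrho^y\big),
\]
where the supremum is over the measurements of both players. Alice's information about $y$ is the ensemble $\omega_y=\pi(y)\Tr_B\varrho^y$. The usual Bell scenario is the case in which $\varrho^y$ does not depend on $y$.

\subsubsection{Relativistic commitments}\label{sec:protocol}

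We recall the protocol of \cite{Lunghi}. The prover and the verifier each have one agent at each of two sites, and the rounds alternate between the sites. The prover's agents, whom we call the provers, share independent uniform elements $r_1,\dots,r_m\in\F_d$. To commit to $s\in\F_d$, they put $r_0=s$ and proceed as follows.
\begin{itemize}
\item In round $k=1,\dots,m$, the verifier sends a fresh uniform challenge $x_k\in\F_d$ and receives the answer $a_k=x_kr_{k-1}+r_k$.
\item In round $m+1$, the provers open the commitment by sending $s$ and $c=r_m$.
\item The verifier accepts if $c$ equals the element $r_m$ computed from
\begin{equation}\label{eq:recursion}
r_0=s,\qquad r_k=a_k-x_kr_{k-1}.
\end{equation}
\end{itemize}
Each answer is masked by a fresh uniform element, so the verifier learns nothing about $s$ before the opening. The rounds are timed so that $x_k$ cannot reach the other site before round $k+1$ ends.

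We give dishonest provers every power that respects this timing. They start with a state on two registers $R_1\otimes T_1$. The register $R_k$ is the system used to answer round $k$, and $T_k$ is stored elsewhere. For $k=1,\dots,m$ they apply, in parallel,
\begin{itemize}
\item an instrument $\mathcal I_k$, depending on $x_k$, that acts on $R_k$ and outputs $a_k$ and a register $M_k$;
\item a channel $\mathcal C_{k+1}$, not depending on $x_k$, from $T_k\otimes M_{k-1}$ to $R_{k+1}\otimes T_{k+1}$.
\end{itemize}
Here $M_0$ is trivial, and $M_k$ may contain copies of $x_k$ and $a_k$. Finally they measure $R_{m+1}$ to obtain $c$. Thus everything produced in round $k$ is available from round $k+2$ on. The registers may have any dimension. Appendix~\ref{app:model} shows that every spacetime circuit obeying the timing has this form. For dishonest provers, $r_k$ always denotes the random variable defined by \eqref{eq:recursion}.

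\subsection{Guessing a hash value}

\begin{theorem}\label{thm:hash}
Let $(h_x)$ be $\delta$-universal on $\mathcal L$. Let $(\omega_\ell)_{\ell\in\mathcal L}$ be an ensemble on a finite-dimensional Hilbert space, and let $\{A^x_a\}_a$ be a measurement for each $x$. Then
\[
\E_x\sum_\ell\Tr\big(A^x_{h_x(\ell)}\,\omega_\ell\big)\le\pg(\omega)+\eta(\delta).
\]
\end{theorem}

The left side is the probability of guessing $h_x(\ell)$ after seeing $x$. The argument behind the leftover hash lemma bounds it by $\sqrt{\pg(\omega)+\delta}$. The complete proof of Theorem~\ref{thm:hash} is in Section~\ref{sec:methods} and Appendix~\ref{app:sharp}.

\begin{proof}[Sketch of the proof]
Take $\sigma$ optimal in \eqref{eq:dual}, and add a small multiple of $\sum_\ell\omega_\ell$ to obtain an operator $\tau$. It would suffice for $\tau$ to dominate the sum of the $\omega_\ell$ over each fiber of $h_x$. This holds when the states in the fiber are orthogonal for the inner product defined by $\tau^{-1}$. In general it holds up to a remainder controlled by the off-diagonal blocks of their Gram matrix. Each such block occurs with probability at most $\delta$, and a second moment estimate shows that no measurement gains much from the remainder.
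\end{proof}

\subsection{Decoding a single measurement}

\begin{theorem}\label{thm:decode}
Let $(h_x)$ be $\delta$-universal on $\mathcal L$, and let $\{A^x_a\}_a$ be measurements on a Hilbert space $\mathcal H$ of any dimension. There is a measurement $\{E_\ell\}_{\ell\in\mathcal L}$ on $\mathcal H$ such that
\[
\E_x A^x_{h_x(\ell)}\preceq E_\ell+\eta(\delta)I\qquad\text{for all }\ell\in\mathcal L.
\]
\end{theorem}

\begin{proof}
Put $W_\ell=\E_xA^x_{h_x(\ell)}$, and suppose first that $\mathcal H$ is finite dimensional. Measurements and ensembles form compact convex sets. The minimax theorem and Theorem~\ref{thm:hash} give
\begin{align*}
\min_{E}\max_\ell\lambda_{\max}(W_\ell-E_\ell)
&=\min_E\max_\omega\sum_\ell\Tr\big((W_\ell-E_\ell)\omega_\ell\big)\\
&=\max_\omega\Big(\sum_\ell\Tr(W_\ell\omega_\ell)-\pg(\omega)\Big)\le\eta(\delta).
\end{align*}

In general, let $P$ be a projection of finite rank. Applying the above to the measurements $\{PA^x_aP\}_a$ on the range of $P$ gives operators $E^P_\ell\succeq0$ with $\sum_\ell E^P_\ell=P$ and $PW_\ell P\preceq E^P_\ell+\eta(\delta)P$. Let $P$ increase to $I$, and pass to a subnet along which each $E^P_\ell$ converges in the weak operator topology. The limits have the required properties.
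\end{proof}

\begin{remark}
For deterministic measurements, Theorem~\ref{thm:decode} is a form of the Johnson bound in list decoding \cite{Johnson}: the fractions on which a function agrees with different codewords sum to at most one, after a small threshold is subtracted from each. The theorem extends this to measurements that do not commute.
\end{remark}

\subsection{Upper bound on $\beta_q$ for CHSH mod $d$}

Given measurements $\{A^x_a\}_a$ with $x,a\in\F_d$, let $\{E_{y,c}\}$ be the measurement that Theorem~\ref{thm:decode} provides for the family \eqref{eq:lines}. Put $E_y=\sum_cE_{y,c}$. Then $\{E_y\}_y$ is a measurement, and
\begin{equation}\label{eq:slope}
\frac1d\sum_xA^x_{xy+c}\preceq E_y+\eta_dI\qquad\text{for all }y,c\in\F_d.
\end{equation}

\begin{theorem}\label{thm:chsh}
In the setting of Section~\ref{sec:chsh},
\[
\pg(\omega)\le\beta_q(\pi,\varrho)\le\pg(\omega)+\eta_d .
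\]
\end{theorem}

\begin{proof}
For the lower bound, Alice makes a guess $y'$ for $y$ and answers $xy'$, and Bob answers $0$. For the upper bound, \eqref{eq:slope} with $c=-b$ gives
\[
\frac1d\sum_{x,b}A^x_{xy-b}\otimes B^y_b\preceq\sum_b(E_y+\eta_dI)\otimes B^y_b=(E_y+\eta_dI)\otimes I .
\]
The winning probability is therefore at most $\sum_y\Tr(E_y\omega_y)+\eta_d$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $\pi$ be uniform and let $\varrho^y$ be independent of $y$, so that $\pg(\omega)=1/d$. When $d$ is a square, classical strategies win with probability $\Omega(d^{-1/2})$ \cite{BS}. Hence the exponent $1/2$ in Theorems~\ref{thm:hash}--\ref{thm:chsh} is optimal.
\end{remark}

\subsection{Binding against quantum provers}

\begin{theorem}\label{thm:binding}
For every first-round instrument $\mathcal I_1$ there is a measurement $\{E_s\}_{s\in\F_d}$ on $R_1$ with the following property. For every $m\ge1$, every $s\in\F_d$, every initial state, and every choice of the remaining operations, the probability $p_s$ that the verifier accepts an opening of $s$ satisfies
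\begin{equation}\label{eq:binding}
p_s\le\Tr(E_s\varrho)+m\eta_d,
\end{equation}
where $\varrho$ is the initial state of $R_1$. In particular, if $\mathcal I_1$ and $\varrho$ do not depend on $s$, while all other operations may, then
\begin{equation}\label{eq:sumbinding}
\sum_{s\in\mathcal S}p_s\le1+|\mathcal S|\,m\eta_d\qquad\text{for every }\mathcal S\subseteq\F_d.
\end{equation}
\end{theorem}

\begin{proof}
Fix $s$ and a strategy. Ignoring the output register of $\mathcal I_k$ leaves, for each challenge $x$, a measurement $\{A^{k,x}_a\}_a$ on $R_k$. Let $\{E^k_y\}_y$ be the corresponding measurement from \eqref{eq:slope}. We take $E_s=E^1_s$, which depends only on $\mathcal I_1$.

For $1\le k\le m$, consider the following experiment. Run the strategy until $r_{k-1}$ and $R_k$ have been produced, and measure $R_k$ with $\{E^k_y\}_y$. Let $g_k$ be the probability that the outcome equals $r_{k-1}$. Define $g_{m+1}$ in the same way, using the provers' opening measurement on $R_{m+1}$. Then
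\[
g_1=\Tr(E_s\varrho),\qquad g_{m+1}=p_s,
\]
so it suffices to show that $g_{k+1}\le g_k+\eta_d$.

Let $c$ be the outcome obtained from $R_{k+1}$ in the experiment defining $g_{k+1}$. It is produced by applying $\mathcal C_{k+1}$ and a measurement to $T_k\otimes M_{k-1}$. These operations neither use $x_k$ nor act on $R_k$, so we may perform them before $x_k$ is drawn. At that point $r_{k-1}$ is also determined. Let $\omega_{y,c}$ be the unnormalized state of $R_k$ on the event that $r_{k-1}=y$ and the outcome is $c$. This ensemble does not depend on $x_k$.

By \eqref{eq:recursion}, we have $c=r_k$ exactly when $a_k=x_kr_{k-1}+c$. Hence \eqref{eq:slope} gives
\[
g_{k+1}=\sum_{y,c}\Tr\Big(\frac1d\sum_xA^{k,x}_{xy+c}\ \omega_{y,c}\Big)
\le\sum_y\Tr\Big(E^k_y\sum_c\omega_{y,c}\Big)+\eta_d .
\]
Trace-preserving operations on $T_k\otimes M_{k-1}$ do not change the joint state of $r_{k-1}$ and $R_k$. The last sum over $y$ is therefore $g_k$, which proves \eqref{eq:binding}. Summing over $\mathcal S$ and using $\sum_{s\in\mathcal S}E_s\preceq I$ gives \eqref{eq:sumbinding}.
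\end{proof}

The term $\Tr(E_s\varrho)$ is the probability of opening $s$ for provers who measure $\{E_s\}_s$ at the start and then commit honestly to the outcome. So cheating gains at most $m\eta_d$ over an honest commitment to a random value. Since \eqref{eq:binding} holds for every initial state, it also applies when the value to be opened is correlated with the provers' systems.

To obtain $m\eta_d\le\varepsilon$ it is enough to use messages of $2\log_2(m/\varepsilon)+O(\log\log(m/\varepsilon))$ bits. For example, $d=2^{128}$ and $m=5\cdot10^9$ give $m\eta_d<2.2\cdot10^{-8}$.

\section{Discussion}

We showed that for large $d$, the quantum value of CHSH mod $d$ is determined up to a small additive error by Alice's ability to guess Bob's input. This gives a commitment protocol with classical honest parties at a fixed distance, arbitrary duration, and security against all quantum provers. The protocol is the one that has already been implemented, and the message length needed is asymptotically the same as in the classical security proofs.

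Some questions remain. We do not know whether the factor $\sqrt{\log d}$ is necessary. Our bound is weaker than \eqref{eq:BS} for uniform inputs without side information, so it does not determine the exact value sought in \cite{KLM} for $d>3$, and it does not decide whether \eqref{eq:BS} has the right order for prime $d$ \cite{BS}. We worked with tensor products of Hilbert spaces; a commuting-operator version would need the measurement of Theorem~\ref{thm:decode} to lie in Alice's algebra. Finally, that measurement comes from a duality argument, and an efficient construction would be of interest for proofs of knowledge.

\section{Methods}\label{sec:methods}

This section develops three tools and uses them to prove Theorem~\ref{thm:hash} with the error $3\delta^{1/3}$.

\subsection{Gram matrices of the fibers}

Let the data be as in Theorem~\ref{thm:hash}, on a Hilbert space $\mathcal H$. Put $\rho=\sum_\ell\omega_\ell$ and $p=\pg(\omega)$. After compressing the measurements to the range of $\rho$, we may assume $\rho\succ0$.

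Let $V_\ell$ be the range of $\omega_\ell$, and let $\Xi_\ell:V_\ell\to\mathcal H$ be the restriction of $\omega_\ell^{1/2}$. Then $\Xi_\ell\Xi_\ell^*=\omega_\ell$, and $w_\ell=\Xi_\ell^*\Xi_\ell$ is positive definite on $V_\ell$.

For a pair $(x,a)$, we write $A=A^x_a$ and define
\[
V=\bigoplus_{\ell:\,h_x(\ell)=a}V_\ell,\qquad
\Xi:V\to\mathcal H,\quad \Xi(v_\ell)_\ell=\sum_\ell\Xi_\ell v_\ell .
\]
The dependence on $(x,a)$ is left implicit. For a quantity $f$ depending on $(x,a)$, set
\[
\avg{f}=\E_x\sum_af(x,a).
\]
Since $\Xi\Xi^*$ is the sum of the $\omega_\ell$ over the fiber, the left side in Theorem~\ref{thm:hash} is
\[
\beta=\avg{\Tr(A\,\Xi\Xi^*)}.
\]

For $K\succeq0$ on $\mathcal H$, we split the Gram matrix into its diagonal and off-diagonal blocks:
\[
\Xi^*K\Xi=D(K)+O(K),\qquad D(K)=\bigoplus_\ell\Xi_\ell^*K\Xi_\ell .
\]
We write $w=D(I)=\bigoplus_\ell w_\ell$. Universality enters only through the next lemma.

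\begin{lemma}\label{lem:collision}
Let $K\succeq0$ on $\mathcal H$ and Hermitian operators $Z_\ell$ on $V_\ell$ be independent of $(x,a)$, and let $Z=\bigoplus_\ell Z_\ell$ on $V$. Then
\[
\avg{\|Z\,O(K)\|_2^2}\le\delta\sum_\ell\Tr\big(Z_\ell\,\Xi_\ell^*K\rho K\Xi_\ell\,Z_\ell\big).
\]
In particular, $\avg{\|O(K)\|_2^2}\le\delta\Tr(K\rho K\rho)$.
\end{lemma}

\begin{proof}
For $\ell\ne\ell'$, the block $Z_\ell\Xi_\ell^*K\Xi_{\ell'}$ has squared norm $\Tr(Z_\ell\Xi_\ell^*K\omega_{\ell'}K\Xi_\ell Z_\ell)$. It occurs for one value of $a$ if $h_x(\ell)=h_x(\ell')$, and for none otherwise. Average over $x$, sum over $\ell\neq\ell'$, and add the nonnegative terms with $\ell'=\ell$.
\end{proof}

\subsection{An approximate dual solution}

Let $\sigma$ be optimal in \eqref{eq:dual}. For a parameter $t>0$, put
\[
\tau=\sigma+t\rho,\qquad D=D(\tau^{-1}),\qquad O=O(\tau^{-1}),\qquad S=I-D .
\]
Then $\Tr\tau=p+t$. Denote the blocks of $D$ and $S$ by $D_\ell$ and $S_\ell$, and let
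\[
C_\ell=\Xi_\ell^*\tau^{-1}\rho\,\tau^{-1}\Xi_\ell .
\]

\begin{lemma}\label{lem:dominate}
We have $0\prec S_\ell\preceq I$ and $tC_\ell\preceq S_\ell$. Moreover, suppose that for each $(x,a)$ an operator $N\succeq0$ on $V$ satisfies $O\preceq S+N$, and put $F=N(I+N)^{-1}$. Then
\begin{equation}\label{eq:remainder}
\beta\le p+t+\avg{\Tr(A\,\Xi F\Xi^*)}.
\end{equation}
\end{lemma}

\begin{proof}
Since $(1+t)\omega_\ell\preceq\tau$, we have $0\preceq D_\ell\preceq(1+t)^{-1}I$, which gives the first claim. Conjugating $\omega_\ell+t\rho\preceq\tau$ by $\tau^{-1}\Xi_\ell$ gives $D_\ell^2+tC_\ell\preceq D_\ell$. Hence $tC_\ell\preceq D_\ell-D_\ell^2\preceq S_\ell$.

The hypothesis on $N$ says that $\Xi^*\tau^{-1}\Xi\preceq I+N$. So $\tau^{-1/2}\Xi(I+N)^{-1/2}$ is a contraction, and therefore $\Xi(I+N)^{-1}\Xi^*\preceq\tau$. As $(I+N)^{-1}=I-F$, this reads
\[
\Xi\Xi^*\preceq\tau+\Xi F\Xi^* .
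\]
Take the trace against $A$ and use $\avg{\Tr(A\tau)}=\Tr\tau$.
\end{proof}

\subsection{Estimating the remainder}

The next lemma is the Cauchy--Schwarz step familiar from leftover hashing \cite{Renner}.

\begin{lemma}\label{lem:cs}
Let $\kappa\succ0$ be a fixed operator on $\mathcal H$, and let $Y:V\to\mathcal H$ depend on $(x,a)$. Then
\[
\avg{\Tr(AYY^*)}\le(\Tr\kappa)^{1/2}\,\avg{\|Y^*\kappa^{-1/2}Y\|_2^2}^{1/2}.
\]
\end{lemma}

\begin{proof}
The number $\Tr(AYY^*)$ is the Hilbert--Schmidt inner product of $\kappa^{1/4}A\kappa^{1/4}$ and $\kappa^{-1/4}YY^*\kappa^{-1/4}$. The second operator has the same nonzero eigenvalues as $Y^*\kappa^{-1/2}Y$. For the first, $A\preceq I$ gives
\[
\avg{\|\kappa^{1/4}A\kappa^{1/4}\|_2^2}=\avg{\Tr(\kappa^{1/2}A\kappa^{1/2}A)}\le\avg{\Tr(\kappa A)}=\Tr\kappa .
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop:cube}
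We have $\beta\le p+3\delta^{1/3}$.
\end{proposition}

\begin{proof}
In Lemma~\ref{lem:dominate}, take $N$ to be the positive part of $O$. Then $0\preceq F\preceq I$ and $F^2\preceq O^2$. Put $D'=D(\tau^{-1/2})$ and $O'=O(\tau^{-1/2})$. We have
\[
\|F^{1/2}D'F^{1/2}\|_2^2=\Tr(D'FD'F)\le\|D'F\|_2^2\le\|D'O\|_2^2 .
\]
So $Y=\Xi F^{1/2}$ satisfies
\[
\|Y^*\tau^{-1/2}Y\|_2=\|F^{1/2}(D'+O')F^{1/2}\|_2\le\|D'O\|_2+\|O'\|_2 .
\]

We bound both terms with Lemma~\ref{lem:collision}. Since $\tau^{-1/2}\rho\,\tau^{-1/2}\preceq t^{-1}I$,
\[
\avg{\|O'\|_2^2}\le\delta\Tr(\tau^{-1/2}\rho\,\tau^{-1/2}\rho)\le\delta/t .
\]
Since $C_\ell\preceq t^{-1}I$ and $\tau^{-1/2}\omega_\ell\tau^{-1/2}\preceq I$,
\[
\avg{\|D'O\|_2^2}\le\delta\sum_\ell\Tr(D'_\ell C_\ell D'_\ell)
\le\frac\delta t\sum_\ell\Tr(\tau^{-1/2}\omega_\ell\tau^{-1/2}\omega_\ell)\le\delta/t .
\]
Lemma~\ref{lem:cs} with $\kappa=\tau$ and \eqref{eq:remainder} now give
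\[
\beta\le p+t+2\sqrt{(p+t)\delta/t}.
\]
Take $t=\delta^{1/3}$. If $p+t\le1$, the right side is at most $p+3\delta^{1/3}$. Otherwise the claim follows from $\beta\le1$.
\end{proof}

\section*{Data and code availability}
The proofs use no data and no computer calculations.

\appendix

\section{Proof of Theorem~\ref{thm:hash}}\label{app:sharp}

We keep the notation of Section~\ref{sec:methods}. By Proposition~\ref{prop:cube}, it remains to prove
\begin{equation}\label{eq:goal}
\beta\le p+7\sqrt{\delta\gamma},\qquad\text{where }\gamma=\log_2(16/\delta)\ge4 .
\end{equation}
We may assume $\delta<1$. The first lemma uses the slack $S$, which Proposition~\ref{prop:cube} discarded, to make $N$ small against the block-diagonal weight $w$. The second lemma reduces the remainder in \eqref{eq:remainder} to that weight.

\begin{lemma}\label{lem:slack}
There are operators $N\succeq0$ with $O\preceq S+N$ and $\avg{\Tr(wN)}\le\delta/(4t)$.
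\end{lemma}

\begin{proof}
Define
\[
\Lambda=(S^{1/2}wS^{1/2})^{1/2},\qquad Z=S^{-1/2}\Lambda S^{-1/2},\qquad \tilde O=S^{-1/2}OS^{-1/2}.
\]
The operators $\Lambda$ and $Z$ are positive definite and block diagonal, their blocks do not depend on $(x,a)$, and $ZSZ=w$. In an orthonormal eigenbasis of $\Lambda$ with eigenvalues $\lambda_i$, let
\[
X_{ij}=\frac{\lambda_i^2}{\lambda_i^2+\lambda_j^2}\,\tilde O_{ij}.
\]
Then $\tilde O=X+X^*\preceq I+X^*X$, so $N=S^{1/2}X^*XS^{1/2}$ satisfies $O\preceq S+N$. Symmetrizing in $i$ and $j$ gives
\[
\Tr(wN)=\sum_{i,j}|X_{ij}|^2\lambda_j^2
=\frac12\sum_{i,j}|\tilde O_{ij}|^2\frac{\lambda_i^2\lambda_j^2}{\lambda_i^2+\lambda_j^2}
\le\frac14\sum_{i,j}|\tilde O_{ij}|^2\lambda_i\lambda_j .
\]
The last sum equals $\Tr(\Lambda\tilde O\Lambda\tilde O)=\Tr(ZOZO)$, which is at most $\|ZO\|_2^2$. By Lemma~\ref{lem:collision} and the inequality $tC_\ell\preceq S_\ell$,
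\[
\avg{\|ZO\|_2^2}\le\delta\sum_\ell\Tr(Z_\ell C_\ell Z_\ell)\le\frac\delta t\sum_\ell\Tr w_\ell=\frac\delta t .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:split}
For each $(x,a)$ there is a decomposition $\Xi=Y_0+Y_1$ such that
\[
Y_0^*Y_0\preceq w\qquad\text{and}\qquad\avg{\Tr(AY_1Y_1^*)}\le\sqrt{8\delta\gamma}.
\]
\end{lemma}

\begin{proof}
We use a variant of the Powers--St{\o}rmer inequality \cite{PS}: for $P,Q\succeq0$,
\begin{equation}\label{eq:PS}
\|(P-Q)^2\|_2\le\|P^2-Q^2\|_2 .
\end{equation}
To see this, take an orthonormal eigenbasis of $P-Q$ with eigenvalues $\nu_k$. In this basis $(P^2-Q^2)_{kk}=\nu_k(P+Q)_{kk}$ and $(P+Q)_{kk}\ge|\nu_k|$. Hence $\|P^2-Q^2\|_2^2\ge\sum_k\nu_k^4$.

For $j\ge0$, let $\Pi_j$ be the spectral projection of $\rho$ for the interval $(2^{-j-1},2^{-j}]$. Put $\mu_j=\Tr(\Pi_j\rho)$ and $\kappa=\sum_j2^{-j}\Pi_j$. Then $\sum_j\Pi_j=I$, $\sum_j\mu_j=1$ and $\Tr\kappa\le2$.

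Let $\Gamma_j=\Xi^*\Pi_j\Xi$, and let $\Pi_j\Xi=U_j\Gamma_j^{1/2}$ be the polar decomposition. The partial isometry $U_j$ has its range in $\Pi_j\mathcal H$, so $U_i^*U_j=0$ for $i\ne j$. Define
\[
\Delta_j=\Gamma_j^{1/2}-D(\Pi_j)^{1/2},\qquad
Y_0=\sum_jU_jD(\Pi_j)^{1/2},\qquad Y_1=\sum_jU_j\Delta_j .
\]
Then $\Xi=Y_0+Y_1$ and $Y_0^*Y_0\preceq\sum_jD(\Pi_j)=w$. Moreover,
\begin{equation}\label{eq:Y1}
0\preceq Y_1^*\kappa^{-1/2}Y_1\preceq\sum_jG_j,\qquad\text{where }G_j=2^{j/2}\Delta_j^2 .
\end{equation}

We need three estimates on $G_j$. First, \eqref{eq:PS} and Lemma~\ref{lem:collision} give
\begin{equation}\label{eq:G2}
\avg{\|G_j\|_2^2}\le2^j\avg{\|O(\Pi_j)\|_2^2}\le2^j\delta\Tr(\Pi_j\rho\,\Pi_j\rho)\le\delta\mu_j .
\end{equation}
Second, $\Gamma_j$ and $D(\Pi_j)$ have norm at most $\|\Pi_j\rho\,\Pi_j\|\le2^{-j}$, because $\Xi\Xi^*\preceq\rho$ and $\omega_\ell\preceq\rho$. As $\Delta_j$ is a difference of two positive semidefinite operators, $\|\Delta_j\|\le2^{-j/2}$. Third, $\Tr\Delta_j^2\le\Tr\Gamma_j+\Tr D(\Pi_j)=2\Tr\Gamma_j$, and $\avg{\Tr\Gamma_j}=\mu_j$. Thus
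\begin{equation}\label{eq:G1}
\|G_j\|\le2^{-j/2},\qquad\avg{\Tr G_j}\le2\cdot2^{j/2}\mu_j .
\end{equation}

Let $L=\lceil2\log_2(1/\delta)\rceil\ge1$, and expand $\|\sum_jG_j\|_2^2=\sum_{i,j}\Tr(G_iG_j)$. For nearby indices we use $2\Tr(G_iG_j)\le\|G_i\|_2^2+\|G_j\|_2^2$ and \eqref{eq:G2}:
\[
\sum_{|i-j|<L}\avg{\Tr(G_iG_j)}\le(2L-1)\delta .
\]
For distant indices we use $\Tr(G_iG_j)\le\|G_i\|\Tr G_j$ with $i>j$, and \eqref{eq:G1}:
\[
\sum_{|i-j|\ge L}\avg{\Tr(G_iG_j)}\le4\sum_j\mu_j\sum_{n\ge L}2^{-n/2}\le14\cdot2^{-L/2}\le14\delta .
\]
The total is at most $(4\log_2(1/\delta)+15)\delta\le4\delta\gamma$. The claim follows from \eqref{eq:Y1} and Lemma~\ref{lem:cs}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal}]
Take $N$ from Lemma~\ref{lem:slack} and $Y_0,Y_1$ from Lemma~\ref{lem:split}. The operator $F=N(I+N)^{-1}$ satisfies $0\preceq F\preceq I$ and $F\preceq N$. Since $\Xi F\Xi^*\preceq2Y_0FY_0^*+2Y_1FY_1^*$ and $0\preceq A\preceq I$,
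\[
\Tr(A\,\Xi F\Xi^*)\le2\Tr(wN)+2\Tr(AY_1Y_1^*).
\]
So \eqref{eq:remainder} gives
\[
\beta\le p+t+\frac{\delta}{2t}+2\sqrt{8\delta\gamma}.
\]
Take $t=\sqrt{\delta/2}$. As $\gamma\ge4$, the error is at most $(2^{-1/2}+4\sqrt2)\sqrt{\delta\gamma}<7\sqrt{\delta\gamma}$.
\end{proof}

\section{Strategies in spacetime}\label{app:model}

Consider any number of dishonest agents, whose actions form a finite circuit of quantum operations with wires along causal curves. Count the opening as answer $m+1$. The timing of the protocol ensures that the past of answer $k$ contains neither $x_{k-1}$ nor any $x_j$ with $j>k$. We regroup this circuit into the form of Section~\ref{sec:protocol}.

Delete all gates that are not in the past of any answer. Label each remaining gate by the least $k$ such that it is in the past of answer $k$. Labels do not decrease along wires. A gate with label $k$ is assigned to $\mathcal I_k$ if it has $x_k$ in its past, and to $\mathcal C_k$ otherwise. We route $x_k$ and $a_k$ through $\mathcal I_k$.

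No wire leads from $\mathcal I_k$ to $\mathcal C_k$, by the definition of $\mathcal C_k$. No wire leads from $\mathcal I_k$ to a gate with label $k+1$, since $x_k$ would then be in the past of answer $k+1$. So the wires leaving $\mathcal I_k$ are first used by gates with label at least $k+2$, and we collect them in $M_k$. The wires entering $\mathcal I_k$, other than the challenge, form $R_k$. All other wires pass through the registers $T_k$, and $\mathcal C_1$ prepares the initial state. This is the required form. If the choice of $s$ is not in the past of the first answer, then $\mathcal C_1$ and $\mathcal I_1$ do not depend on $s$, so \eqref{eq:sumbinding} applies.

\end{document}
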